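\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\sG}{\mathsf G}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemm}{Lemma}
\newtheorem{coro}{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Local rigidity relative to an arbitrary factor]{Local rigidity of higher rank affine $\Z^k$ actions relative to an arbitrary factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth $\Z^k$ action which is affine and of higher rank along the fibers of a principal torus bundle keeps this form under perturbation, up to a $C^\infty$ change of coordinates. The action on the base is arbitrary, and no arithmetic, volume or intersection condition is put on the perturbation. As a consequence, the KAM rigidity theorem of Damjanovi\'c and Fayad for a circle factor holds in a neighborhood that does not depend on the Diophantine constants. These results extend to a class of actions on nilmanifolds.
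\end{abstract}

\maketitle

\section{Introduction}

\subsection{Local rigidity and rank-one factors}

All actions below are $C^\infty$ actions on closed connected manifolds. The $C^r$ distance between two $\Z^k$ actions is measured on a fixed finite set of generators, and $e_1,\dots,e_k$ is the standard basis. An action is \emph{locally rigid} if all nearby actions are $C^\infty$ conjugate to it. For an affine action on a torus, this property is governed by the following condition on the linear part, which makes sense for any finite dimensional representation of $\Z^k$.

\medskip
\noindent (HR) \emph{There is a subgroup of $\Z^k$, isomorphic to $\Z^2$, none of whose nonzero elements has a root of unity as an eigenvalue.}
\medskip

Damjanovi\'c and Katok \cite{DK} proved that (HR) implies local rigidity. If (HR) fails, the linear part has a rank-one factor. Damjanovi\'c and Fayad \cite{DF} treated the case where this factor is the identity. They consider products $\rho\times\cR_\omega$ on $\T^{d_1}\times\T^{d_2}$, where $\rho$ satisfies (HR) and $\cR_\omega(e_i)$ is the translation by $\omega_i$. Their arithmetic condition is
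\begin{equation}\label{sdc}
\max_{1\le i\le k}\bigl|\chi(e_i)-e^{2\pi\mathrm i\langle n,\omega_i\rangle}\bigr|\ge\gamma|n|^{-\tau}\qquad\text{for all }n\in\Z^{d_2}\setminus\{0\}.
\end{equation}
We call $\omega$ \emph{Diophantine relative to $\rho$} if \eqref{sdc} holds, with some $\gamma,\tau>0$, for $\chi=1$ and for every joint eigenvalue $\chi:\Z^k\to\mathbb C^*$ of the linear part of $\rho$. A \emph{rotation vector} of a perturbed generator is its mean displacement in the $\T^{d_2}$ direction with respect to one of its invariant probability measures.

Theorem 1 of \cite{DF} says that a perturbation with such rotation vectors $\omega_i$ is smoothly conjugate to $\rho\times\cR_\omega$ if it is $\varepsilon(\gamma,\tau)$-small in $C^{r(\tau)}$. Theorem 2 of \cite{DF} linearizes perturbed nondegenerate families outside a small set of parameters. These results do not describe the remaining perturbations. They also give no positive statement when the rank-one factor is not the identity.

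\subsection{Rigidity relative to a factor}

We describe \emph{all} small perturbations, for \emph{any} factor. Let $P\to M$ be a principal $\T^d$ bundle, with the torus action written $z\mapsto z+t$. A $\Z^k$ action $\alpha$ on $P$ is an \emph{affine extension} with linear part $\mathbf A:\Z^k\to \mathrm{GL}(d,\Z)$ if
\[
\alpha(a)(z+t)=\alpha(a)(z)+\mathbf A(a)t .
\]
It then projects to an action $\varphi$ on $M$. When $P=\T^d\times M$, the affine extensions are the actions $(x,y)\mapsto(\mathbf A(a)x+u_a(y),\varphi(a)y)$.

We say that \emph{the perturbations of $\alpha$ reduce to} a given class of actions if the following holds. For every $s$ there is $r$, and then for every $\delta>0$ there is $\varepsilon>0$, such that for each action $\beta$ with $\dist_{C^r}(\beta,\alpha)<\varepsilon$ there is a $C^\infty$ diffeomorphism $H$ with $\dist_{C^s}(H,\id)<\delta$ and with $H^{-1}\beta H$ in that class.

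\begin{theo}\label{main}
Let $\alpha$ be an affine extension of an arbitrary $\Z^k$ action on $M$, and assume that its linear part satisfies (HR). Then the perturbations of $\alpha$ reduce to affine extensions with the same linear part.
\end{theo}

So the invariant fibration persists as a $C^\infty$ fibration, together with the affine structure of its fibers. The action on the fibers may have Jordan blocks and need not contain an Anosov element. The action on the base may expand faster than that on the fibers, and it need not preserve a volume. The theorem applies in particular to every affine action on a torus whose linear part satisfies (HR) on some invariant subtorus, whatever the quotient action is.

For products, the fiber can be a nilmanifold $X=\sG/\Gamma$, with $\sG$ simply connected and nilpotent. An affine action $\rho$ on $X$ satisfies $\rho(a)(gx)=\hat\rho(a)(g)\,\rho(a)(x)$ for a homomorphism $\hat\rho:\Z^k\to\operatorname{Aut}(\sG)$. Its linear part is the corresponding representation on the Lie algebra of $\sG$.

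\begin{theo}\label{nil}
Let $\rho$ be an affine action on a torus or nilmanifold $X$ whose linear part satisfies (HR), and let $\varphi$ be any $\Z^k$ action on $M$. Then the perturbations of $\rho\times\varphi$ reduce to actions of the form
\begin{equation}\label{nf}
(x,y)\mapsto\bigl(u_a(y)\,\rho(a)x,\ \varphi'(a)y\bigr),\qquad u_a\in C^\infty(M,\sG),
\end{equation}
where $\varphi'$ is a smooth action on $M$.
\end{theo}

For nonabelian $\sG$ this hypothesis involves the whole Lie algebra. It is therefore stronger than the absence of rank-one factors, which involves only the abelianization.

Theorem \ref{nil} turns linearization into a question on $M$, where global results may be available.

\begin{theo}\label{rot}
Let $\rho$ be as in Theorem \ref{nil}, and consider actions $\beta$ on $X\times\T^{d_2}$.

(1) Let $d_2=1$. There are $r$ and $\varepsilon>0$, \emph{depending only on $\rho$}, with the following property. If $\beta$ is $\varepsilon$-close in $C^r$ to the product of $\rho$ with some action by rotations, then each $\beta(e_i)$ has a unique rotation number $\omega_i$. If $\omega$ is Diophantine relative to $\rho$, with any constants, then $\beta$ is $C^\infty$ conjugate to $\rho\times\cR_\omega$.

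(2) Let $d_2$ be arbitrary. Given $\gamma,\tau>0$, there are $r$ and $\varepsilon>0$ with the following property. Let $\omega$ be Diophantine relative to $\rho$, with any constants, and let it satisfy \eqref{sdc} for $\chi=1$ with the constants $\gamma,\tau$. If $\beta$ is $\varepsilon$-close in $C^r$ to $\rho\times\cR_\omega$ and $\omega_i$ is a rotation vector of $\beta(e_i)$ for each $i$, then $\beta$ is $C^\infty$ conjugate to $\rho\times\cR_\omega$.
\end{theo}

In a perturbed family as in \cite[Theorem 2]{DF}, Theorem \ref{nil} gives a smooth normal form at every parameter, including the excluded ones. For a circle factor, Theorem \ref{rot}(1) linearizes every member whose rotation numbers are Diophantine relative to $\rho$, with no transversality or regularity in the parameter. We do not revisit the measure estimate of \cite{DF}.

There are two more cases in which the term $u_a$ can be removed.

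\begin{coro}\label{cor}
Let $\rho$ be as in Theorem \ref{nil}.

(1) Fix $\delta>0$. Let $\beta$ be sufficiently close to $\rho\times\id_M$. Assume that every submanifold which is $\delta$-close in $C^1$ to some $X\times\{y\}$ meets its image under each $\beta(e_i)$. Then $\beta$ is $C^\infty$ conjugate to $\rho\times\id_M$.

(2) Fix $a\in\Z^k$ such that $\rho(a)$ has hyperbolic linear part. Let $\beta$ be sufficiently close to $\rho\times\varphi$, and assume that $\|D\varphi'(pa)\|_{C^0}$ grows subexponentially as $|p|\to\infty$, where $\varphi'$ is the factor in \eqref{nf}. Then $\beta$ is $C^\infty$ conjugate to $\rho\times\varphi'$.
\end{coro}

When $M$ is a point, Theorem \ref{main} amounts to the theorem of \cite{DK}. Apart from \cite{DF}, the closest result is that of Chen and Damjanovi\'c \cite{CD}. They treat rational translation factors under an intersection condition, and Corollary \ref{cor}(1) for tori is theirs. They ask for the nilmanifold version in \cite[Problem 1]{CD}, which we obtain under the hypothesis of Theorem \ref{nil}. In both \cite{DF} and \cite{CD} the factor is isometric, and the hypotheses force it to stay so after perturbation. KAM rigidity of parabolic affine actions is studied in \cite{DFS}.

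Geometric methods are available when there is enough hyperbolicity; see \cite{DWX}. Damjanovi\'c and Zhang \cite{DZ} show that a smooth rank-one factor of an Anosov action persists if some element is trivial on the factor and Anosov on the fibers. Their theorem allows $C^1$-small perturbations and rank-one fibers, so it neither contains nor is contained in ours. They also report forthcoming work on the smoothness of conjugacies transversally to rank-one factors of Anosov actions. Local rigidity for automorphisms of nilmanifolds is the subject of the preprint \cite{SY}, and we claim no priority for Theorem \ref{nil} when $M$ is a point. For higher rank lattices, products with trivial or isometric actions are treated in \cite{NT,FM}.

\subsection{The normal form is not always a product}

Let $\rho$ be the $\Z^2$ action on $\T^3$ given by the totally positive units of a totally real cubic field. Let $\mathbf e$ be a common eigenvector, with eigenvalues $e^{\lambda(a)}$. Take $g\in C^\infty(\T,\R)$ with $g(y)=y$ near $0$, an integer $q\geq1$ and $\delta>0$. The flow of the vector field
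\[
(\xi+\delta g(y)^q)\,\partial_\xi+q^{-1}g(y)\,\partial_y
\]
on $\R\times\T$ has the form $(e^t\xi+u^t(y),\psi^t(y))$. Near $y=0$ we have $\psi^t(y)=e^{t/q}y$ and $u^t(y)=\delta te^ty^q$. If $q$ is large and then $\delta$ is small, the action
\[
\beta(a)(x,y)=\bigl(\rho(a)x+u^{\lambda(a)}(y)\mathbf e,\ \psi^{\lambda(a)}(y)\bigr)
\]
is as close as we like to $\rho\times\id$ in $C^\infty$.

Suppose that a smooth diffeomorphism, $C^1$-close to the identity, conjugates $\beta$ to a product $\rho\times\varphi'$. Then $\beta$ preserves a smooth graph $x=f(y)$ near $x=0$, so $f\circ\psi^{\lambda(a)}=\rho(a)f+u^{\lambda(a)}\mathbf e$. The coefficients of $y^q$ in the $\mathbf e$-coordinate give $\delta\lambda(a)=0$ for all $a$, which is false. Hence $u_a$ cannot be dropped from Theorem \ref{nil}, even for a trivial circle factor.

\subsection{Method and plan}

We use a KAM scheme. Commutation makes the linearized equations solvable up to a quadratic error, an idea due to Moser \cite{Mo}. The obstructions are removed by the higher rank argument of \cite{KS,DK}. Two further difficulties have to be handled.

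First, the fiber average of the perturbation cannot be removed. We put it into the model, so the model changes at each step and its generators commute only approximately.

Second, over a general base the estimates for the linearized equations lose a number of derivatives proportional to their order. Such a loss is harmless only if the ratio is small (compare \cite{LZ}), and here it can be arbitrarily large. However, solving up to fiber frequency $N$ uses only $O(\log N)$ iterates. This multiplies the frequencies along the base by a fixed power $N^\kappa$, and it hardly increases those along the fibers. We therefore work at frequency $N$ along the fibers and $N^K$ along the base, with $K$ large compared with $\kappa$. A KAM scheme that treats different directions differently appears, for algebraic actions, in the work of Wang \cite{W}.

Sections \ref{step} and \ref{kam} prove Theorem \ref{main}. Section \ref{secnil} proves Theorem \ref{nil}, and Section \ref{secrot} proves Theorem \ref{rot} and Corollary \ref{cor}. The calculus estimates are collected in the Appendix.

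\section{The inductive step}\label{step}

Fix $\alpha$ as in Theorem \ref{main}. Choose generators $a_1,\dots,a_m$ of $\Z^k$ that include the standard basis and such that $a_1,a_2$ generate a subgroup as in (HR). Put $\alpha_i=\alpha(a_i)$ and $A_i=\mathbf A(a_i)$.

Choose a principal connection on $P$ and a Riemannian metric on $M$. Then $TP$ is the sum of the vertical bundle $P\times\R^d$ and the horizontal bundle, which is the pullback of $TM$. Let $\nabla$ be the sum of the trivial connection and the pulled back Levi-Civita connection. For $N\ge1$ put
\[
|\xi|_N^2=N^2|\xi^{\rm ver}|^2+N^{2K}|\xi^{\rm hor}|^2,\qquad |\xi|=|\xi|_1 .
\]
The integer $K\geq1$ depends only on $\alpha$ and is fixed in \eqref{K}. All these metrics are parallel for $\nabla$. They and $\nabla$ are invariant under the translations $T_t:z\mapsto z+t$.

\smallskip
\emph{Vector fields.} Let $\|v\|_j=\max_{l\le j}\sup|\nabla^lv|$. Put $E_v(z)=\exp_zv(z)$, where $\exp$ is the exponential map of $\nabla$. The Fourier modes of $v$, its average and its truncations are
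\[
v_n=\int_{\T^d}e^{-2\pi\mathrm i\langle n,t\rangle}\,T_t^*v\,dt,\qquad \bar v=v_0,\qquad \Pi_Rv=\sum_{|n|\le R}v_n .
\]
We have $\|v_n\|_j\le\|v\|_j$, and hence $\|\Pi_Rv\|_j\le CR^d\|v\|_j$. The \emph{spectrum} of $v$ is $\{n:v_n\ne0\}$.

A vector $\xi\in\R^d$ defines a parallel vertical field. The derivative $\nabla_\xi$ is the Lie derivative $\cL_\xi$, which commutes with $\nabla$. So, whichever slot $\xi$ occupies,
\begin{equation}\label{vert}
\nabla^jv(\dots,\xi,\dots)=\nabla^{j-1}(\cL_\xi v)(\dots),\qquad \cL_\xi v_n=2\pi\mathrm i\langle n,\xi\rangle v_n .
\end{equation}

\smallskip
\emph{Maps.} For $F:P\to P$ and $j\ge1$, let $\nabla^jF=\nabla^{j-1}DF$. Let $|F|_{j,N}$ be the supremum of its norm when the arguments and the value are all measured with $|\cdot|_N$. Put $|F|_j=|F|_{j,1}$ and
\[
[F]_{r,N}=\max_{2\le j\le r}|F|_{j,N}^{1/(j-1)} .
\]

A \emph{component} of $\nabla^jF$ is obtained by taking each argument vertical or horizontal, and projecting the value to one of the two bundles. Up to a factor depending only on $j$, $|F|_{j,N}$ is the largest norm of a component. The component with all arguments vertical and with horizontal value is called \emph{exceptional}. It vanishes if $F$ maps fibers to fibers.

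Replace $N$ by $\mu N$, with $\mu\ge1$. The norm of a component with $l$ vertical arguments is multiplied by $\mu^{1-l-K(j-l)}$ if its value is vertical, and by $\mu^{K-l-K(j-l)}$ if its value is horizontal. So this factor is
\begin{equation}\label{scale}
\mu^{K-j}\ \text{ for the exceptional component},\qquad \le\mu^{1-j}\ \text{ for all others.}
\end{equation}

\smallskip
\emph{Tuples.} A tuple $F=(F_1,\dots,F_m)$ that is $C^0$-close to $(\alpha_i)$ can be written uniquely as $F_i=\alpha_iE_{w_i}$ with small $w_i$. Put
\[
\Delta(F)=\max_i\|w_i-\bar w_i\|_0,\qquad [F]_{r,N}=\max_i[F_i]_{r,N}.
\]
Then $\Delta(F)=0$ if and only if $F_iT_t=T_{A_it}F_i$ for all $i$ and $t$. Fix a small $\varepsilon_0>0$, independent of $K$. We call $F$ \emph{admissible} if the $F_i$ are commuting smooth diffeomorphisms and $\|w_i\|_2\le\varepsilon_0$ for all $i$.

\begin{prop}\label{ind}
There are constants $b_0$, $C_j$ and $\bar N(b)$, and for each admissible $F$ and each $N\ge2$ a smooth vector field $h=h(F,N)$, with the following property. Suppose that $b\ge b_0$ is an integer, $N\ge\bar N(b)$, and
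\begin{equation}\label{hyp}
\Delta(F)\le N^{-b},\qquad [F]_{8b,N}\le1 .
\end{equation}
Then $E_h$ is a diffeomorphism. With $F_i^+=E_h^{-1}F_iE_h$ and $N_+=N^{3/2}$ we have
\begin{align}
\|h\|_j&\le C_jN^{2Kj-b/2}&&\text{for all }j\ge0,\label{c1}\\
\Delta(F^+)&\le N_+^{-(b+1)},\label{c2}\\
[F^+]_{r,N_+}&\le C_rN^{-1/6}\max(1,[F]_{r,N})&&\text{for all }r\ge2.\label{c3}
\end{align}
\end{prop}

It will be important that $h$ and the $C_j$ do not depend on $b$.

In the proof we assume \eqref{hyp} and write $r_0=8b$. Constants $C,c>0$ and exponents $\sigma$ may change from line to line. They depend only on $\alpha$ and the choices made above, unless a subscript shows a further dependence. In particular, $\sigma$ never depends on $b$ or on the order of a derivative. We take $b_0$ large compared with $d$, $K$ and the finitely many exponents $\sigma$ that occur, and then take $\bar N(b)$ large.

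\subsection{Linearization of the conjugacy equation}

Since $|\xi|\le|\xi|_N$, admissibility and \eqref{hyp} give $|\nabla^jF_i(\xi_1,\dots,\xi_j)|\le C\prod_l|\xi_l|_N$ for $1\le j\le r_0$. The vector $w_i(z)$ is a fixed smooth function of $(z,F_i(z))$. By the chain rule \eqref{faa}, $\nabla^jw_i$ satisfies the same bound with a constant $C_b$. Using \eqref{vert}, we get
\begin{equation}\label{w1}
\|w_i\|_{r_0}\le C_bN^{Kr_0},\qquad \|(w_i)_n\|_0\le C_b(N/|n|)^{r_0}\quad(n\ne0).
\end{equation}
Put $L=N^{K+1}$. We interpolate the first bound with $\Delta(F)\le N^{-b}$, and also with $\|w_i\|_1\le\varepsilon_0$. Since $b\le r_0$ and $Kr_0/(r_0-1)\le K+1$, this gives
\begin{equation}\label{w2}
\|w_i-\bar w_i\|_j\le C_bN^{-b}L^j,\qquad \|w_i\|_j\le C_bL^{j-1}\qquad(1\le j\le r_0).
\end{equation}
In particular $\theta:=\max_i\|w_i-\bar w_i\|_1\le C_bN^{K+1-b}$.

The model at this step is
\[
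G_i=\alpha_iE_{\bar w_i},\qquad U_iy=G_i^*y=(DG_i)^{-1}(y\circ G_i).
\]
The maps $G_i^{\pm1}$ are bounded in $C^2$. So there is $\Lambda\ge2$, independent of $K$, that bounds $|G_i^{\pm1}|_1$ and the norms of $U_i^{\pm1}$ on $C^0$ and on $C^1$. From $G_iT_t=T_{A_it}G_i$ we get
\begin{equation}\label{shift}
(U_iy)_{A_i^{\mathsf T}n}=U_i(y_n).
\end{equation}
By \eqref{w2}, \eqref{expder} and Proposition \ref{comp}(i),(ii),
\begin{equation}\label{G}
[G_i^{\pm1}]_{r_0,1}\le C_bL .
\end{equation}

Define
\[
J_i(z)=(D_zE_{\bar w_i})^{-1}\circ D_{\bar w_i(z)}\exp_z,\qquad v_i=J_i(w_i-\bar w_i).
\]
The maps $\zeta\mapsto\exp_z(\bar w_i(z)+\zeta)$ and $\zeta\mapsto E_{\bar w_i}(\exp_zJ_i\zeta)$ are bounded in $C^2$ and have the same $1$-jet at $0$. Hence
\begin{equation}\label{FG}
\dist_{C^0}(F_i,G_iE_{v_i})\le C\theta^2 .
\end{equation}
The field of endomorphisms $J_i$ is $\T^d$-invariant. So $\bar v_i=0$, and $(v_i)_n=J_i(w_i)_n$ for $n\neq0$. Moreover $J_i$ is a fixed smooth function of the $1$-jet of $\bar w_i$, so $\|J_i\|_1\le C$ and $\|J_i\|_j\le C_bL^j$ for $j<r_0$. With $R=N^{5/4}$, estimates \eqref{w1} and \eqref{w2} give
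\begin{equation}\label{v}
\begin{gathered}
\|v_i\|_0\le CN^{-b},\qquad\|v_i\|_1\le C\theta,\qquad \|v_i\|_j\le C_bL^j\quad(j<r_0),\\
\|v_i-\Pi_Rv_i\|_0\le C_bN^{r_0}R^{d-r_0}\le C_bN^{2d-2b}.
\end{gathered}
\end{equation}

If $h$ is small in $C^1$, then \eqref{FG} and \eqref{taylor} show that
\begin{equation}\label{new}
\dist_{C^0}(E_h^{-1}F_iE_h,\,G_i)\le C\|v_i-(U_i-1)h\|_0+C(\theta+\|h\|_1)^2 .
\end{equation}
So we have to solve the equations $(U_i-1)h=v_i$ approximately.

\subsection{Linearization of the commutation relations}

We have $F_iF_j=F_jF_i$ and $\dist_{C^1}(F_i,G_i)\le C\theta$, and all these maps are bounded in $C^2$. Therefore $(G_jG_i)^{-1}G_iG_j=E_{c_{ij}}$ with $\|c_{ij}\|_1\le C\theta$. This map commutes with the torus action, so $c_{ij}=\bar c_{ij}$. Since $U_jU_i=E_{c_{ij}}^*U_iU_j$, the last estimate in \eqref{taylor} gives
\begin{equation}\label{comm}
\|(U_iU_j-U_jU_i)y\|_0\le C\theta\|y\|_1 .
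\end{equation}

Put $\psi_{ij}=(U_i-1)v_j-(U_j-1)v_i$. By \eqref{FG} and \eqref{taylor}, up to errors $O(\theta^2)$ in $C^0$,
\[
F_iF_j=G_jG_iE_{c_{ij}+U_jv_i+v_j},\qquad F_jF_i=G_jG_iE_{U_iv_j+v_i}.
\]
Hence $\|\psi_{ij}-c_{ij}\|_0\le C\theta^2$. By \eqref{shift}, $\psi_{ij}$ has zero average. Averaging the last inequality gives $\|c_{ij}\|_0\le C\theta^2$, and so
\begin{equation}\label{psi}
\|\psi_{ij}\|_0\le C\theta^2 .
\end{equation}

\subsection{An approximate solution of the linear equations}

Put $A=A_1^{\mathsf T}$ and $B=A_2^{\mathsf T}$. Condition (HR) enters through the following known estimates; see \cite[Section 4]{DK}.

\begin{lemm}\label{arith}
There are $c,c_0>0$ such that for every $n\in\Z^d\setminus\{0\}$:

(i) $|A^pB^qn|\ge c\,e^{c_0(|p|+|q|)}|n|^{-d}$ for all $p,q\in\Z$;

(ii) $|A^pn|\ge c(1+|p|)^{-d}|n|$ holds either for all $p\ge0$ or for all $p\le0$.
\end{lemm}

Let $\ell=\lceil(d+3)c_0^{-1}\log R\rceil$.

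\begin{lemm}\label{lin}
Let $R$ be large, and let $y_1,\dots,y_m$ be vector fields with spectrum in $\{0<|n|\le R\}$. Put
\[
h^0=-\Pi_{R^{16/15}}\sum_{p=0}^{\ell-1}U_1^py_1 .
\]
Then for every $i$,
\[
\|(U_i-1)h^0-y_i\|_0\le R^\sigma\Bigl(\theta\|y_1\|_1+\max_j\|(U_j-1)y_1-(U_1-1)y_j\|_0\Bigr).
\]
\end{lemm}

Both lemmas are proved in \S\ref{prooflem}.

\subsection{Proof of Proposition \ref{ind}}

Choose a positive integer $\kappa$ such that $\Lambda^\ell\le N^\kappa$ for all $N\ge2$. It depends only on $\Lambda$, $c_0$ and $d$. Set
\begin{equation}\label{K}
K=6\kappa+6,\qquad N_*=R^{16/15}=N^{4/3},\qquad Q=N_*^K .
\end{equation}
With this choice, $N^{2\kappa}L=Q/N$. Let $h^0$ be the field of Lemma \ref{lin} for $y_i=\Pi_Rv_i$. Define
\[
h=S_Qh^0,
\]
where $S_Q$ is the smoothing operator in \eqref{smooth}. This is a real vector field, and it depends only on $F$ and $N$.

\smallskip
\emph{Proof of \eqref{c1}.} By \eqref{v}, $\|h^0\|_0\le N^{\sigma-b}$. Hence
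\begin{equation}\label{h}
\|h\|_j\le C_jQ^jN^{\sigma-b}\qquad(j\ge0).
\end{equation}
This gives \eqref{c1}, and it shows that $E_h$ is a diffeomorphism.

\smallskip
\emph{Proof of \eqref{c2}.} Proposition \ref{comp}(iii), together with \eqref{G} and \eqref{v}, gives
\[
\|h^0\|_{r_0-1}\le C_bN^\sigma(\Lambda^{2\ell}L)^{r_0-1}\le C_bN^\sigma(Q/N)^{r_0-1}.
\]
By \eqref{smooth}, $\|h-h^0\|_0\le C_bN^{\sigma+1-r_0}$. Next, Lemma \ref{lin}, \eqref{v} and \eqref{psi} give $\|(U_i-1)h^0-v_i\|_0\le C_bN^{\sigma-2b}$. So the same bound holds with $h$ in place of $h^0$. By \eqref{new} and \eqref{h},
\[
\dist_{C^0}(F_i^+,G_i)\le C_bN^{\sigma-2b}.
\]
Write $F_i^+=\alpha_iE_{w_i^+}$. Since $\bar w_i$ is invariant,
\[
\Delta(F^+)\le2\max_i\|w_i^+-\bar w_i\|_0\le C_bN^{\sigma-2b}.
\]
This is at most $N^{-3(b+1)/2}$ when $b\ge2\sigma+5$ and $N\ge C_b$.

\smallskip
\emph{Proof of \eqref{c3}.} By Proposition \ref{comp}(i), it is enough to prove the following two claims for every $r\ge2$.

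\medskip
\noindent\textbf{Claim 1.} \emph{$|E_h^{\pm1}|_{1,N_+}\le2$ and $[E_h^{\pm1}]_{r,N_+}\le C_rN^{-1/6}$.}
\medskip

The spectrum of $h^0$ lies in $\{|n|\le N_*\}$, and $S_Q$ commutes with the torus action. Apply \eqref{vert} and \eqref{smooth} to each of the $O(N_*^d)$ modes. Each vertical argument of $\nabla^jh$ contributes a factor $N_*$, and each horizontal argument a factor $Q=N_*^K$. Thus
\[
|\nabla^jh(\xi_1,\dots,\xi_j)|\le C_jN^{\sigma-b}\prod_l|\xi_l|_{N_*}\qquad(j\ge0).
\]
By \eqref{expder}, the same bound holds for $\nabla^jE_h$ when $j\ge2$. Now $|\xi|_{N_*}\le N^{-1/6}|\xi|_{N_+}$, $|\xi|_{N_+}\le N_+^K|\xi|$ and $N_+^KN^{\sigma-b}\le1$. Hence $|E_h|_{j,N_+}\le C_jN^{-j/6}$ for $j\ge2$.

Parallel transport is an isometry for $|\cdot|_{N_+}$. In that norm, $DE_h$ differs from it by at most $CN_+^K\|h\|_1\le1/2$. This gives the bound on the first derivatives, and Proposition \ref{comp}(ii) gives the remaining bound for $E_h^{-1}$.

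\medskip
\noindent\textbf{Claim 2.} \emph{$|F_i|_{1,N_+}\le C$ and $[F_i]_{r,N_+}\le C_rN^{-1/4}\max(1,[F_i]_{r,N})$.}
\medskip

Apply \eqref{scale} with $\mu=N^{1/2}$. The norm of each component of $\nabla^jF_i$ is multiplied by at most $N^{-(j-1)/4}$, except possibly for the exceptional component when $j\le2K$.

We estimate that component directly. Its value at $z$ is a fixed smooth function of $w_i(z)$ and of the vertical derivatives of $w_i$ at $z$ of orders $1,\dots,j$. This function vanishes when those derivatives vanish. Indeed, it then takes the same value as for an invariant field $w'$ with $w'(z)=w_i(z)$, and $\alpha_iE_{w'}$ maps fibers to fibers. The vertical derivatives of $w_i$ are those of $w_i-\bar w_i$. So, by \eqref{w2}, the unweighted norm of the exceptional component is at most
\[
C\|w_i-\bar w_i\|_{2K}\le C_bN^{2K(K+1)-b}\le N_+^{-K}\qquad(1\le j\le 2K).
\]
Its norm for $|\cdot|_{N_+}$ is therefore at most $N_+^{-j}$. We conclude that
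\[
|F_i|_{j,N_+}\le C_jN^{-(j-1)/4}\max(1,|F_i|_{j,N})\qquad(j\ge2).
\]
For $j=1$, the exceptional component is at most $N_+^{-1}$. The other components are bounded by their unweighted norms, by \eqref{scale}. This proves Claim 2 and the proposition. \qed

\subsection{Proofs of Lemmas \ref{arith} and \ref{lin}}\label{prooflem}

\begin{proof}[Proof of Lemma \ref{arith}]
(i) Fix a maximal chain of subspaces of $\mathbb Q^d$ invariant under $A$ and $B$. Take the first subspace containing $n$, and let $n'\ne0$ be the image of $n$ in the corresponding successive quotient. This quotient is a simple module over the commutative algebra $\mathbb Q[A,B]$. So it can be identified with a number field of degree at most $d$, on which $A$ and $B$ act as multiplication by units $\zeta_1$ and $\zeta_2$.

The element $n'$ lies in a fixed lattice of the field, so its algebraic norm is at least $c$ in modulus. Also $|\iota(n')|\le C|n|$ for every complex embedding $\iota$. It follows that $|\iota(n')|\ge c|n|^{-d}$ for every $\iota$.

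The homomorphism $(p,q)\mapsto(\log|\iota(\zeta_1^p\zeta_2^q)|)_\iota$ is injective, by (HR) and Kronecker's theorem. Its image is discrete and its coordinates add up to zero. Hence its largest coordinate is at least $c_0(|p|+|q|)$. Since $|A^pB^qn|\ge c\max_\iota|\iota(\zeta_1^p\zeta_2^qn')|$, (i) follows.

(ii) Write $n=n^++n^-$ according to the generalized eigenspaces of $A$ with eigenvalues of modulus $\ge1$ and $<1$. For $p\ge0$, the norm of $A^{-p}$ on the first space and that of $A^p$ on the second are at most $C(1+p)^d$. If $|n^+|\ge|n|/2$, we get the inequality for $p\ge0$. Otherwise $|n^-|\ge|n|/2$, and we get it for $p\le0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lin}]
Write $y\approx y'$ if $\|y-y'\|_0$ is bounded by the right-hand side of the asserted estimate, for some $\sigma$. Since $\ell=O(\log R)$, this relation survives the application of $O(\ell)$ operators $U_i^{\pm1}$. It also survives projections to Fourier modes and sums of polynomially many terms.

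Telescoping \eqref{comm} gives $\|(U_iU_1^p-U_1^pU_i)y_1\|_0\le C|p|\Lambda^{|p|+1}\theta\|y_1\|_1$. So for $-\ell\le p'<p''\le\ell$,
\begin{equation}\label{tel}
(U_i-1)\sum_{p=p'}^{p''-1}U_1^py_1\approx\sum_{p=p'}^{p''-1}U_1^p(U_1-1)y_i=(U_1^{p''}-U_1^{p'})y_i .
\end{equation}
By \eqref{shift}, Lemma \ref{arith}(i) and the choice of $\ell$,
\begin{equation}\label{escape}
\Pi_{R^2}U_2^qU_1^py_i=0\qquad\text{if }|p|+|q|\ge\ell .
\end{equation}

Put
\[
h^+=-\sum_{p=0}^{\ell-1}U_1^py_1,\qquad h^-=\sum_{p=-\ell}^{-1}U_1^py_1,\qquad O=h^--h^+ .
\]
By \eqref{tel} with $i=2$,
\[
U_2^\ell O-O=\sum_{q=0}^{\ell-1}U_2^q(U_2-1)O\approx\sum_{q=0}^{\ell-1}U_2^q(U_1^\ell-U_1^{-\ell})y_2 .
\]
By \eqref{escape}, $\Pi_{R^2}$ annihilates $U_2^\ell O$ and the last sum. Hence $\Pi_{R^2}O\approx0$.

Now let $R^{16/15}<|n|\le R^2$. Then $c(1+\ell)^{-d}|n|>R$, so by Lemma \ref{arith}(ii) one of $h^+_n$ and $h^-_n$ is zero. Thus $h_n^+$ equals $0$ or $-O_n$. Summing over these $n$ gives $h^0\approx\Pi_{R^2}h^+$.

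Finally, $U_i$ changes the modulus of a frequency by a bounded factor. For large $R$ we therefore have
\begin{align*}
(U_i-1)h^0&=\Pi_{R^{3/2}}(U_i-1)h^0\approx\Pi_{R^{3/2}}(U_i-1)\Pi_{R^2}h^+\\
&=\Pi_{R^{3/2}}(U_i-1)h^+\approx\Pi_{R^{3/2}}(y_i-U_1^\ell y_i)=y_i ,
\end{align*}
where the last two steps use \eqref{tel} and \eqref{escape}.
\end{proof}

\section{The KAM scheme}\label{kam}

Given an action $\beta$ and a number $N_0$, put $F^{(0)}=(\beta(a_i))_i$. As long as Proposition \ref{ind} applies, define
\begin{gather*}
N_{\nu+1}=N_\nu^{3/2},\qquad h_\nu=h(F^{(\nu)},N_\nu),\\
H_{\nu+1}=E_{h_0}\circ\dots\circ E_{h_\nu},\qquad F^{(\nu+1)}=H_{\nu+1}^{-1}F^{(0)}H_{\nu+1}.
\end{gather*}

\begin{lemm}\label{conv}
Let $s\ge2$, and let $b\ge\max(b_0,4K(s+1)+2)$ be an integer. Given $\delta>0$, let $N_0$ be large enough, and then let $\beta$ be close enough to $\alpha$ in $C^{8b}$. Then:

(i) the construction continues for all $\nu$, and $\dist_{C^s}(H_\nu,\id)\le\delta/2$;

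(ii) for every integer $b'\ge b$, the pair $(F^{(\nu)},N_\nu)$ satisfies \eqref{hyp} with exponent $b'$ for all large $\nu$.
\end{lemm}

\begin{proof}
(i) The $\alpha_i$ map fibers to fibers, so \eqref{scale} gives $[\alpha_i]_{8b,N_0}\le C_b/N_0\le1/2$. Also $\Delta$ vanishes on $(\alpha_i)$. Hence $F^{(0)}$ is admissible and satisfies \eqref{hyp} with $N=N_0$ if $\beta$ is close enough to $\alpha$.

Assume that the tuples up to $F^{(\nu)}$ are admissible and satisfy \eqref{hyp}. We may suppose that $C_{8b}N_0^{-1/6}\le1$. Then \eqref{c2} and \eqref{c3} give \eqref{hyp} at step $\nu+1$.

By \eqref{c1}, $\sum_{l\le\nu}\|h_l\|_{s+1}\le C_s\sum_lN_l^{-1}$, which tends to $0$ as $N_0\to\infty$. By Proposition \ref{prod}, $H_{\nu+1}$ is then as close as we like to the identity in $C^s$, uniformly in $\nu$. The map $(H,F)\mapsto H^{-1}FH$ is continuous in the $C^2$ topology at $(\id,\alpha_i)$. So $F^{(\nu+1)}$ is admissible, and the induction continues.

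(ii) Fix $r\ge2$, and let $x_\nu=\max(1,[F^{(\nu)}]_{r,N_\nu})$. This is finite because $\beta$ is smooth. By \eqref{c3}, $x_{\nu+1}\le\max(1,x_\nu/2)$ for large $\nu$, so $x_\nu=1$ from some point on. Thus the second inequality of \eqref{hyp} eventually holds for any exponent $b'$.

If \eqref{hyp} eventually holds with exponent $b'$, then \eqref{c2} applies with that exponent as soon as $N_\nu\ge\bar N(b')$. Here we use that $h_\nu$ does not depend on the exponent. This gives the first inequality of \eqref{hyp} with $b'+1$, and (ii) follows by induction on $b'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Given $s$, take $b$ as in Lemma \ref{conv} and $r=8b$. For each $j$, part (ii) with $b'\ge4Kj+2$ and \eqref{c1} give $\|h_\nu\|_j\le C_jN_\nu^{-1}$ for large $\nu$. By Proposition \ref{prod}, $H_\nu$ converges in $C^\infty$ to a diffeomorphism $H$, and $\dist_{C^s}(H,\id)<\delta$. Since $\Delta(F^{(\nu)})\to0$, we have $\Delta(H^{-1}F^{(0)}H)=0$. So $H^{-1}\beta H$ is an affine extension with linear part $\mathbf A$.
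\end{proof}

\section{Proof of Theorem \ref{nil}}\label{secnil}

We first need an exact version of Lemma \ref{lin}. Fourier modes of vector-valued functions on $P$ are defined in the same way as for vector fields.

\begin{prop}\label{coh}
Let $\alpha$ be an affine extension on $P$ whose linear part satisfies (HR). Let $\pi$ be a representation of $\Z^k$ on a finite dimensional space $W$, and put $U_if=\pi(a_i)^{-1}f\circ\alpha_i$. Suppose that $f_1,\dots,f_m\in C^\infty(P,W)$ have zero fiber averages and satisfy
\begin{equation}\label{cocycle}
(U_i-1)f_j=(U_j-1)f_i\qquad\text{for all }i,j.
\end{equation}
Then there is $g\in C^\infty(P,W)$ with $f_i=(U_i-1)g$ for all $i$. Moreover, for every $s$ we have $\|g\|_s\le C\|f_1\|_{s'}$. For fixed linear part and fixed $\pi$, the numbers $C$ and $s'$ depend only on $s$ and on a bound for the $C^s$ norms of the $\alpha_i^{\pm1}$.
\end{prop}

\begin{proof}
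The $U_i$ commute and satisfy \eqref{shift}. Let $e^{c_1}\geq1$ bound the norms of the $U_i^{\pm1}$ on $C^s$. For $n\ne0$ put $n'=A^{-p}B^{-q}n$. Lemma \ref{arith}(i) gives $e^{(c_1+1)(|p|+|q|)}\le C(|n||n'|)^{c_2}$, where $c_2=d(c_1+1)/c_0$. Also $\|f_{n'}\|_s\le C_l|n'|^{-l}\|f\|_{s+l}$ for every smooth $f$. Therefore
\begin{equation}\label{decay}
\|(U_1^pU_2^qf)_n\|_s\le C_l\,e^{-|p|-|q|}\,|n|^{c_2}|n'|^{c_2-l}\|f\|_{s+l}.
\end{equation}
Taking $l\ge c_2$, we see that the series below converge absolutely in each Fourier mode. We treat them as formal Fourier series.

Let $O=\sum_{p\in\Z}U_1^pf_1$. By \eqref{cocycle}, $(U_2-1)O=\sum_pU_1^p(U_1-1)f_2=0$. So $O_n=(U_2^qO)_n$ for all $q$, and this tends to $0$ as $q\to\infty$ by \eqref{decay}. We can thus define
\[
g=-\sum_{p\ge0}U_1^pf_1=\sum_{p<0}U_1^pf_1 .
\]
By \eqref{cocycle}, $(U_i-1)g=f_i$ in each mode.

For each $n$, Lemma \ref{arith}(ii) shows that $|n'|\ge c(1+|p|)^{-d}|n|$ in all the terms of one of the two sums. Then \eqref{decay} gives $\|g_n\|_s\le C_l|n|^{2c_2-l}\|f_1\|_{s+l}$. We take $l>2c_2+d$ and sum over $n$. Since $s$ is arbitrary, $g$ is smooth.
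\end{proof}

Let $\sG=\sG^1\supset\sG^2\supset\dots\supset\sG^{l_0+1}=\{1\}$ be the lower central series, and put $P_l=(\sG/\sG^{l+1}\Gamma)\times M$. Then $P_0=M$, and each $P_l\to P_{l-1}$ is a principal torus bundle. An action of the form \eqref{nf} induces an affine extension on each of these bundles. Its linear part is the representation induced by $\hat\rho$ on $W_l=\sG^l/\sG^{l+1}$, which satisfies (HR).

We use a subscript $i$ for the objects attached to the generator $a_i$. If the action \eqref{nf} is close to $\rho\times\varphi$, we can choose the $u_i$ close to the identity of $\sG$. Then
\begin{equation}\label{nab}
(u_i\circ\varphi'_j)\,\hat\rho_i(u_j)=(u_j\circ\varphi'_i)\,\hat\rho_j(u_i),
\end{equation}
because both sides are close to the identity and act in the same way on $X$.

We prove Theorem \ref{nil} by induction on $l_0$. The case $l_0=0$ is trivial. Each of the finitely many steps below produces objects that are small in a prescribed $C^s$ norm if its input is small in a high enough norm. The words ``small'' and ``close'' are meant in this sense.

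By Theorem \ref{main}, we may assume that $\beta$ is an affine extension of an action $\beta'$ on $P_{l_0-1}$, which is close to the unperturbed one. By induction, a diffeomorphism close to the identity brings $\beta'$ to the form \eqref{nf}. Lift it to a bundle automorphism of $P_{l_0}$ by parallel transport along short geodesics. After conjugating by the lift, we may assume that $\beta'$ has the form \eqref{nf}, with maps $u_i':M\to\sG/\sG^{l_0}$ close to the identity.

Lift the $u_i'$ to maps $u_i'':M\to\sG$ close to the identity, and put
\[
\beta_i''(x,y)=(u_i''(y)\rho_ix,\varphi_i'y).
\]
The maps $\beta_i$ and $\beta_i''$ are close, have the same linear part on the torus fibers, and both cover $\beta_i'$. So $\beta_i(z)=\beta_i''(z+f_i(z'))$, where $z'\in P_{l_0-1}$ is the projection of $z$ and $f_i:P_{l_0-1}\to W_{l_0}$ is small. By \eqref{nab} for the $u_i'$, we have $\beta_i''\beta_j''(z)=\beta_j''\beta_i''(z+c_{ij}(y))$ with small maps $c_{ij}:M\to W_{l_0}$.

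Put $U_if=\hat\rho_i^{-1}f\circ\beta_i'$. Then $\beta_i\beta_j(z)=\beta_i''\beta_j''(z+f_j+U_jf_i)$. As all the terms are small, the commutation of $\beta_i$ and $\beta_j$ gives the following identity in $W_{l_0}$:
\begin{equation}\label{inh}
(U_i-1)f_j-(U_j-1)f_i=c_{ij}(y).
\end{equation}

If $l_0\ge2$, average along the fibers of $P_{l_0-1}\to P_{l_0-2}$. This commutes with the $U_i$ and does not change $c_{ij}$. So the functions $f_i-\bar f_i$ satisfy \eqref{cocycle}, and Proposition \ref{coh} applies to them. The averages $\bar f_i$ satisfy \eqref{inh} on $P_{l_0-2}$. Repeating this down to $P_0=M$, we obtain
\[
f_i=f_i^0(y)+(U_i-1)g
\]
with small smooth maps $f_i^0:M\to W_{l_0}$ and $g:P_{l_0-1}\to W_{l_0}$. For $l_0=1$ this holds with $g=0$.

Conjugation by $z\mapsto z+g(z')$ turns $\beta_i$ into $z\mapsto\beta_i''(z+f_i^0(y))$. This map has the form \eqref{nf}, and that form is preserved by composition and inversion. \qed

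\section{Proofs of Theorem \ref{rot} and Corollary \ref{cor}}\label{secrot}

\begin{lemm}\label{remove}
Consider an action \eqref{nf} satisfying \eqref{nab}. On $C^\infty(M,W_l)$ put $U_if=\hat\rho_i^{-1}f\circ\varphi'_i$. Suppose that, for each $l$, every solution of \eqref{cocycle} has the form $f_i=(U_i-1)g$ with $g$ smooth. Then the action is $C^\infty$ conjugate to $\rho\times\varphi'$. The hypothesis holds if one of the operators $U_i-1$ is invertible on each $C^\infty(M,W_l)$.
\end{lemm}

\begin{proof}
For $g\in C^\infty(M,\sG)$, conjugation by $(x,y)\mapsto(g(y)x,y)$ replaces $u_i$ by $(g\circ\varphi_i')^{-1}u_i\,\hat\rho_i(g)$ and preserves \eqref{nab}. Suppose that the $u_i$ take values in $\sG^l$, and let $f_i$ be the image of $\hat\rho_i^{-1}(u_i)$ in $W_l$. Then \eqref{nab} becomes \eqref{cocycle}. Solve $f_i=(U_i-1)g$ and lift $g$ to $\sG^l$. After conjugation, the $u_i$ take values in $\sG^{l+1}$. After $l_0$ steps they are trivial.

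If $U_i-1$ is invertible, take $g=(U_i-1)^{-1}f_i$. The other equations follow from \eqref{cocycle}.
\end{proof}

We use two known results about commuting smooth diffeomorphisms $\varphi'(e_1),\dots,\varphi'(e_k)$ of $\T^{d_2}$ isotopic to the identity. In both, $\omega_i$ is a rotation vector of $\varphi'(e_i)$, and $\omega$ satisfies \eqref{sdc} for $\chi=1$.

\begin{itemize}
\item[(a)] If $d_2=1$, then $\varphi'$ is $C^\infty$ conjugate to $\cR_\omega$, with no closeness assumption. This is the theorem of Fayad and Khanin \cite{FK}, which extends that of Herman and Yoccoz \cite{Y}. (Generators with rational rotation number may be discarded. The others still satisfy \eqref{sdc} for $\chi=1$, and a homeomorphism commuting with an irrational rotation is a rotation.)
\item[(b)] For any $d_2$, there are $s$ and $\varepsilon'>0$, depending only on $k,d_2,\gamma,\tau$, such that the same conclusion holds if $\dist_{C^s}(\varphi',\cR_\omega)<\varepsilon'$. See \cite[Theorem 2.1]{Pe}, and also \cite{Mo,DF}.
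\end{itemize}

\begin{proof}[Proof of Theorem \ref{rot}]
The actions $\rho\times\cR_\omega$, for $\omega\in(\T^{d_2})^k$, form a compact set. Cover it by finitely many of the neighborhoods given by Theorem \ref{nil}. We obtain $r$ and $\varepsilon$, independent of $\omega$, such that every $\beta$ that is $\varepsilon$-close in $C^r$ to $\rho\times\cR_\omega$ is brought to the form \eqref{nf}, with \eqref{nab}, by a conjugacy close to the identity. In case (1), these numbers depend only on $\rho$. In case (2), we take the neighborhoods so small that also $\dist_{C^s}(\varphi',\cR_\omega)<\varepsilon'$.

A conjugacy close to the identity changes the displacement in the $\T^{d_2}$ direction by a coboundary. So every rotation vector of $\beta(e_i)$ is a rotation vector of $\varphi'(e_i)$. In particular it is unique when $d_2=1$. By (a) or (b), we may change coordinates on $\T^{d_2}$ so that $\varphi'=\cR_\omega$. Relation \eqref{nab} is preserved.

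It remains to check the hypothesis of Lemma \ref{remove}, which involves no smallness. Expand in Fourier series on $\T^{d_2}$, and split $W_l\otimes\mathbb C$ into joint generalized eigenspaces. On the part with frequency $n$ and eigenvalue $\chi$, the operator attached to $e_i$ has the single eigenvalue $\chi(e_i)^{-1}e^{2\pi\mathrm i\langle n,\omega_i\rangle}$.

If $n\ne0$, then by \eqref{sdc} one of the operators $U_i-1$ is invertible on this part, with inverse of norm at most $C|n|^{\tau'\dim W_l}$. Here $\tau'$ is the Diophantine exponent for $\chi$. If $n=0$, then $U_1-1$ is invertible, because $\chi(a_1)\ne1$. On each part we put $g=(U_i-1)^{-1}f_i$ for such an $i$, and \eqref{cocycle} gives the other equations. The resulting Fourier series is smooth, and its real part is the required solution.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) Let $H$ be the conjugacy of Theorem \ref{nil}, taken close enough to the identity in $C^1$. The map $\beta(e_i)$ sends $H(X\times\{y\})$ to $H(X\times\{\varphi'(e_i)y\})$. These two sets meet, so $\varphi'$ is trivial. Then $U_1-1=\hat\rho_1^{-1}-1$ is invertible, and Lemma \ref{remove} applies.

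(2) Include $a$ among the generators, say $a=a_i$. Apply Proposition \ref{comp}(iii) to high powers of $\varphi_i'$. It shows that, for each $s$, the norm of $f\mapsto f\circ\varphi'(pa)$ on $C^s$ grows subexponentially in $|p|$. On functions with values in the unstable space of $\hat\rho_i$, the series $-\sum_{p\ge0}U_i^p$ therefore converges in every $C^s$. On functions with values in the stable space, so does $\sum_{p<0}U_i^p$. Together they invert $U_i-1$, and Lemma \ref{remove} applies.
\end{proof}

\section{Appendix}

\subsection{Interpolation and smoothing}

The following facts about sections of a vector bundle over a closed manifold are standard; see \cite{Ha}. For $i\le j\le l$ with $i<l$,
\[
\|v\|_j\le C_l\|v\|_i^{(l-j)/(l-i)}\|v\|_l^{(j-i)/(l-i)} .
\]
There are real linear operators $S_Q$, $Q\ge1$, such that for all $j\ge0$
\begin{equation}\label{smooth}
\|S_Qv\|_j\le C_jQ^j\|v\|_0,\qquad\|v-S_Qv\|_0\le C_jQ^{-j}\|v\|_j .
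\end{equation}
Our norms are invariant under the torus action. We may therefore replace $S_Q$ by $\int T_{-t}^*S_QT_t^*\,dt$, which still satisfies \eqref{smooth} and commutes with that action.

\subsection{Composition, inversion and iteration}

Repeated use of the Leibniz rule gives
\begin{equation}\label{faa}
\nabla^j(F\circ G)(\xi_1,\dots,\xi_j)=\sum\nabla^lF\bigl(\nabla^{|I_1|}G(\xi_{I_1}),\dots,\nabla^{|I_l|}G(\xi_{I_l})\bigr).
\end{equation}
The sum runs over the partitions of $\{1,\dots,j\}$ into nonempty blocks $I_1,\dots,I_l$, suitably ordered. No derivatives are interchanged, so there are no curvature or torsion terms. The formula also holds when $F$ is a section of a vector bundle with a connection.

\begin{prop}\label{comp}
Let $\Lambda\ge2$. The constants below depend only on $r$ and $\Lambda$.

(i) If $|F|_{1,N},|G|_{1,N}\le\Lambda$, then $[F\circ G]_{r,N}\le C_r\max([F]_{r,N},[G]_{r,N})$.

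(ii) If $|F^{\pm1}|_{1,N}\le\Lambda$, then $[F^{-1}]_{r,N}\le C_r[F]_{r,N}$.

(iii) Let $|G^{\pm1}|_1\le\Lambda$ and $[G^{\pm1}]_{r,1}\le L$, with $L\ge1$. Then for $p\in\Z$,
\[
|G^p|_j\le C_r\Lambda^{j|p|}L^{j-1}\qquad(1\le j\le r).
\]
If also $\|v\|_j\le L^j$ for $0\le j<r$, then
\[
\|(G^p)^*v\|_j\le C_r\Lambda^{(2j+1)|p|}L^j\qquad(0\le j<r).
\]
\end{prop}

\begin{proof}
In each term of \eqref{faa} we have $(l-1)+\sum_i(|I_i|-1)=j-1$. This gives (i). For (ii), apply \eqref{faa} to $F\circ F^{-1}=\id$, whose derivatives of order $j\ge2$ vanish. Solve for the term with $l=1$, and use induction on $j$.

For (iii), we may take $p\ge0$. The case $j=1$ is clear. If the first bound holds for orders less than $j$, then \eqref{faa} for $G\circ G^p$ gives
\[
|G^{p+1}|_j\le\Lambda|G^p|_j+C_r\Lambda^{jp}L^{j-1}.
\]
Since $\Lambda^j\ge2\Lambda$, summing this recursion gives the bound for order $j$.

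Finally, $(G^p)^*v=(DG^{-p}\cdot v)\circ G^p$. The $l$-th derivative of $DG^{-p}\cdot v$ is at most $C_r\Lambda^{(l+1)p}L^l$. One more application of \eqref{faa} gives the last estimate.
\end{proof}

\subsection{The maps $E_v$}

Apply \eqref{faa} to $E_v=\exp\circ v$, using $\nabla$ to split the tangent bundle of $TP$. We get
\begin{equation}\label{expder}
\nabla^jE_v(\xi_1,\dots,\xi_j)=\sum\Theta(v(z))\bigl(\xi_{I_0},\nabla^{|I_1|}v(\xi_{I_1}),\dots,\nabla^{|I_l|}v(\xi_{I_l})\bigr).
\end{equation}
The sum is finite. The sets $I_0,\dots,I_l$ partition the indices, and $I_0$ may be empty. The coefficients $\Theta$ are fixed multilinear maps that depend smoothly on a point of $TP$.

Since $E_0=\id$, the term with $l=0$ is $O(|v(z)|)$ when $j\ge2$. For the same reason, $DE_v$ differs by $O(\|v\|_1)$ from parallel transport along $t\mapsto\exp_z(tv(z))$.

Let $u,v$ be small in $C^1$, and let $G^{\pm1}$ be bounded in $C^2$. Taylor's formula in charts gives
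\begin{equation}\label{taylor}
\begin{aligned}
\dist_{C^0}(E_uE_v,E_{u+v})&\le C\|u\|_1\|v\|_0,\\
\dist_{C^0}(E_v^{-1},E_{-v})&\le C\|v\|_1\|v\|_0,\\
\dist_{C^0}(E_vG,GE_{G^*v})&\le C\|v\|_0^2,\\
\|E_v^*y-y\|_0&\le C\|v\|_1\|y\|_1 .
\end{aligned}
\end{equation}

\begin{prop}\label{prod}
Let $H_{\nu+1}=E_{h_0}\circ\dots\circ E_{h_\nu}$ and $s\ge1$. As $\sum_\nu\|h_\nu\|_{s+1}\to0$, the maps $H_\nu$ tend to the identity in $C^s$, uniformly in $\nu$. If this sum is small and $\sum_\nu\|h_\nu\|_j<\infty$ for all $j$, then $H_\nu$ converges in $C^\infty$ to a diffeomorphism.
\end{prop}

\begin{proof}
By \eqref{faa} and \eqref{expder}, whenever $\|h\|_j\le1$,
\[
\max_{1\le l\le j}|H\circ E_h|_l\le(1+C_j\|h\|_j)\max_{1\le l\le j}|H|_l .
\]
So the $H_\nu$ are uniformly bounded in $C^{s+1}$, and under the second hypothesis they are bounded in every $C^j$. Also $\dist_{C^0}(H_{\nu+1},H_\nu)\le C\|h_\nu\|_0$. Both convergence statements now follow from the Arzel\`a--Ascoli theorem. The limit is a diffeomorphism because it is $C^1$-close to the identity.
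\end{proof}

\end{document}
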